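\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,a4wide}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{example}[thm]{Example}
\newtheorem{problem}[thm]{Problem}

\newcommand{\A}{\mathbb{A}}
\newcommand{\pp}{\mathbb{P}}
\newcommand{\cc}{\mathbb{C}}
\newcommand{\zz}{\mathbb{Z}}
\newcommand{\ff}{\mathbb{F}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\bx}{\mathbf{x}}
\DeclareMathOperator{\val}{val}

\title{Analytic compactifications of affine spaces over non-archimedean fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $k$ be a complete non-archimedean field, of any characteristic. For every $n\geq 3$ we construct a smooth proper $k$-analytic compactification of $\A^n$ which is not bimeromorphic to an algebraic variety. For $n\geq 4$ we construct one on which all meromorphic functions are constant and no hypersurface meets $\A^n$. The bound $n\geq 3$ is sharp: we show that for $k$ algebraically closed every smooth compactification of $\A^2$ is a rational projective surface, which is the non-archimedean form of a theorem of Kodaira.
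\end{abstract}

\maketitle

\section{Introduction}

An \emph{analytic compactification} of an affine space is a proper analytic space which contains it as the complement of a closed analytic subset. Over $\cc$ these have been studied since Hirzebruch's problem list \cite{Hi}; see e.g.\ \cite{Ko,BM,PS,Fu,LZ}. The first question about them is to what extent they are algebraic. Kodaira \cite{Ko} proved that a smooth compactification of $\cc^2$ is a rational surface. Mondal \cite{Mo} classified the normal compactifications of $\cc^2$ with one irreducible curve at infinity, many of which are not algebraic varieties, and Furushima \cite{Fu} found a smooth non-projective compactification of $\cc^3$. These examples are nevertheless \emph{Moishezon}: their \emph{algebraic dimension}, i.e.\ the transcendence degree of the field of meromorphic functions, equals their dimension. We know of no published compactification of an affine space, over any field, which is not Moishezon.

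In this article we determine the dimensions in which algebraicity fails in non-archimedean geometry. Let $k$ be a field which is complete for a non-trivial non-archimedean absolute value, e.g.\ $\mathbb{Q}_p$, $\ff_p((t))$ or $\cc((t))$. From now on a \emph{compactification} is connected, smooth and proper over $k$. We prove the following.

\begin{itemize}
\item If $k$ is algebraically closed, every compactification of $\A^2$ is a rational projective surface (Theorem \ref{plane}).

\item For every $n\geq 3$ there is a compactification of $\A^n$ of algebraic dimension $n-2$ (Theorem \ref{main}).

\item For every $n\geq 4$ there are compactifications of $\A^n$ of each algebraic dimension $0,\ldots,n-4$. In the one of algebraic dimension zero, all hypersurfaces lie at infinity (Theorem \ref{main}).
\end{itemize}

The examples are made from $\pp^n$ by deleting plane cubics with Tate uniformization from the hyperplane at infinity, and closing up the resulting ends by families of cycles of rational curves. The affine space is left untouched. A hypersurface whose branches run into a deleted cubic in a general way is forced to wind infinitely often around the new cycles, and so it ceases to be analytic.

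The local model for this operation is not new. It is the parabolic Inoue surface \cite{In}, which compactifies a line bundle over an elliptic curve by a cycle of rational curves; see also Enoki \cite{En}. That the operation should survive a non-linear perturbation was suggested by two results on complex surfaces: Looijenga's deformations of singular Inoue surfaces to rational surfaces \cite{Lo}, and the Riemann--Hilbert correspondence for the sixth $q$-Painlev\'e equation \cite{JR}. The perturbation is controlled here by a factorization of Birkhoff type on an infinite chain of annuli.

We should be clear about the limits of these results. The proofs use the ultrametric inequality, and we assert nothing over $\cc$. The divisors at infinity of our examples are reducible, and the construction does not lower the algebraic dimension below one when $n=3$.

\begin{problem}
\mbox{}
\begin{enumerate}
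\item Does every compactification of $\A^3$ have a non-constant meromorphic function?
\item Is $\pp^n$ the only compactification of $\A^n$ with a smooth divisor at infinity? For complex K\"ahler manifolds this is a theorem of Li and Zhou \cite{LZ}.
\end{enumerate}
\end{problem}

\subsection{Organization}
Section \ref{prelim} lists the facts of non-archimedean geometry that we use. Section \ref{plane-section} treats the affine plane and is independent of what follows it. In Section \ref{param-section} we parametrize a neighbourhood of a Tate cubic by a punctured bidisc, and in Section \ref{construction} we fill in the puncture to obtain the compactifications. Their hypersurfaces and meromorphic functions are computed in Section \ref{functions}. The factorization lemma is proved in Appendix \ref{cousin-section}.

\section{Preliminaries}\label{prelim}

\subsection{Analytic spaces}
Analytic spaces are those of Berkovich \cite{Be}, and algebraic varieties are identified with their analytifications. Smooth spaces have no boundary. A \emph{$K$-point} is a point with values in a complete extension $K$ of $k$. We use GAGA, the finiteness of coherent cohomology of proper spaces, the theory of irreducible components \cite{Co}, and the following facts.

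\begin{enumerate}
\item[(F1)] A morphism of smooth spaces with invertible differential is \'etale. An \'etale morphism is open, and it is a local isomorphism at each point where it induces an isomorphism of completed residue fields \cite[\S 3]{Be}. Consequently an \'etale morphism which is injective on $K$-points for all $K$ is an open immersion.
\item[(F2)] A smooth space which is compact and Hausdorff is separated and proper \cite[\S\S 1.4, 1.5]{Be}.
\item[(F3)] Let $T$ be a closed analytic subset of $\pp^n$. A closed analytic subset of $\pp^n\setminus T$ of pure dimension greater than $\dim T$ has analytic, hence algebraic, closure in $\pp^n$ (the Remmert--Stein theorem \cite{Lu}).
\item[(F4)] An analytic function on $\A^n$ without zeros is constant.
\end{enumerate}

\subsection{The Tate cubic}
Fix $q\in k$ with $0<|q|<1$, and put $\val x:=\log|x|/\log|q|$. The analytic functions $\theta$ on $\Gm$ with $\theta(qz)=z^{-3}\theta(z)$ have the basis
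\[
\theta_i(z)=\sum_{l\in\zz}q^{il+3l(l-1)/2}z^{i+3l},\qquad i=0,1,2.
\]
They are the sections of a line bundle of degree three on the Tate curve $\Gm/q^{\zz}$ (see \cite[\S 5.1]{FvdP}), so they embed it as a smooth cubic $E=\{F=0\}\subset\pp^2$. We write $\Theta:=(\theta_0,\theta_1,\theta_2)$. The uniformization $\pi:=[\Theta]:\Gm\to E$ is a local isomorphism. We also put
\[
\kappa(a):=\tfrac32a(a-1),\qquad\text{so that}\qquad\kappa(a+1)=\kappa(a)+3a.
\]
Note that $\kappa\leq0$ on $[0,1]$ and that $\kappa$ increases on $[1/2,\infty)$.

\section{Compactifications of the affine plane}\label{plane-section}

\begin{thm}\label{plane}
If $k$ is algebraically closed, then every compactification $X$ of $\A^2$ is a rational projective surface.
\end{thm}

\begin{proof}
Let $D:=X\setminus\A^2$. The complements in $X$ of closed bidiscs are connected and form a basis of neighbourhoods of $D$. So $D$ is a point or a connected projective curve. In the second case let $D_i$ be its components.

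We first show that $D$ is not a point and that the matrix $(D_i\cdot D_j)$ is not negative definite. If it is negative definite, there is an effective divisor $A$ with support $D$ and $A\cdot D_i<0$ for all $i$. After multiplying $A$, the line bundle $\cO(-A)|_D$ is generated by sections $\sigma_1,\ldots,\sigma_r$. Lift them to sections $\tilde\sigma_i$ of $\cO(-A)\subset\cO_X$ on finitely many open sets covering $D$. Two lifts differ by a section of $\cO(-A)$ that vanishes on $D$. By compactness and the ultrametric inequality, the local functions $\max_i|\tilde\sigma_i|$ therefore agree near $D$. They define a continuous function $\rho$ on a neighbourhood of $D$ which vanishes exactly on $D$. If $D$ is a point, let instead $\rho$ be the larger of the absolute values of two local coordinates. For $|c|$ large the line $\{x_1=c\}\subset\A^2$ lies in the domain of $\rho$. On this line $\log\rho$ is finite and subharmonic, and it tends to $-\infty$ at infinity. This contradicts the maximum principle \cite[Chapter 8]{BR}.

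Next we show that $(D_i\cdot D_j)$ is non-singular. Let $\ell$ be a prime different from the residue characteristic. We use \'etale cohomology with coefficients $\ff_\ell$ and the comparison and purity theorems of \cite[\S7]{Be}. Since $H^1(\A^2)=H^2(\A^2)=0$, the Gysin sequence shows that $H^1(X)=0$ and that $H^2(X)$ is spanned by the classes of the $D_i$. Since $H^3_c(\A^2)=0$, the restriction $H^2(X)\to H^2(D)=\bigoplus_i\ff_\ell$ is onto. So the matrix is invertible modulo $\ell$.

It follows that the matrix has a positive eigenvalue. As $D$ is connected, the Perron--Frobenius theorem gives an effective divisor $A$ with support $D$ and $A\cdot D_i>0$ for all $i$. For large $j$ the sheaf $\cO_A(jA)$ is globally generated and has no $H^1$. Hence the dimensions $h^1(X,\cO(jA))$ are eventually non-increasing, and so eventually constant. From then on all sections of $\cO_A(jA)$ lift to $X$, and $|jA|$ has no base points. Since $\A^2$ contains no proper curve, $A$ has positive degree on every curve in $X$. So $|jA|$ defines a finite morphism, and $X$ is projective.

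Let $\omega$ be a section of $K_X^{\otimes m}$ with $m\geq 1$, and write $\omega=g\,(dx_1\wedge dx_2)^m$ on $\A^2$. We estimate $g$ as Kodaira does, using the non-archimedean lemma on logarithmic derivatives (cf.\ \cite{CR}). Let $\eta_R$ be the Gauss point of the bidisc of radius $R$. Then $|x_i\partial_if|\leq|f|$ at $\eta_R$. This is clear for polynomials, and it follows for rational functions and then for all $f$ analytic near $\eta_R$. Cover $X$ by the interiors of finitely many affinoid domains on which $\omega=f_0(df_1\wedge df_2)^m$. As the $f_i$ are bounded, $|g(\eta_R)|R^{2m}$ is bounded independently of $R$. But $|g(\eta_R)|$ is non-decreasing in $R$, so $g=0$.

Thus all plurigenera vanish. In particular $H^2(X,\cO_X)=0$, so the Picard scheme is smooth, and $H^1(X,\ff_\ell)=0$ gives $H^1(X,\cO_X)=0$. By Castelnuovo's criterion, which holds in every characteristic \cite{Za}, $X$ is rational.
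\end{proof}

\section{Parametrizations near a Tate cubic}\label{param-section}

\subsection{Motivation and definitions}

\begin{example}\label{inoue}
The map $(z,u)\mapsto\Theta(z)/u$ identifies the cone $\{F=0\}\setminus\{0\}\subset\A^3$ with the quotient of $\Gm^2$ by $(z,u)\mapsto(qz,z^{-3}u)$. Put $a=\val z$ and $b=\val u$. The function $b+\kappa(a)$ is invariant, and the end of the cone at infinity is the region where it is large. This region has two natural fundamental domains. The first is $0\leq a<1$. There $u$ tends to zero, and adding $\{u=0\}$ gives back the curve $E$. The second is $0<b\leq3a$. There $z$ tends to zero, and adding $\{z=0\}$ gives a cycle of rational curves. This is Inoue's construction.
\end{example}

To do the same for all the surfaces $F=\mathrm{const}$ at once, we introduce a third coordinate $s$ and the map
\[
\gamma_0(z,s,u):=(qz,\,z^{-9}s,\,z^{-3}u).
\]
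It preserves $\val s+3\kappa(\val z)$.

\begin{defn}
A \emph{parametrization} is a map $\xi(z,s,u)=\bx(z,s)/u$, where $u\in\Gm$ and $\bx$ is an analytic map to $\A^3\setminus\{0\}$ with $F(\bx(z,s))=s$. A \emph{small transformation} is a map
\[
\Phi(z,s,u)=(zg,\,sh^3,\,uh),
\]
where $g,h$ are analytic functions of $(z,s)$ and $\|\Phi\|:=\sup\max(|g-1|,|h-1|)<1$. We write $\Phi=(g,h)$. When naming domains we omit the variable $u$.
\end{defn}

If $\xi$ is a parametrization, so are $\xi\gamma_0$ and $\xi\Phi$. Small transformations preserve $|z|$, $|s|$ and $|u|$. For an integer $j$ and for $I=\{j\}$, $[j,j+1]$ or $[j,\infty]$, let
\[
W_I:=\{(z,s):\ \val z\in I,\ |s|\leq1\}.
\]
Thus $W_{[j,\infty]}$ is a closed bidisc. The following lemma is proved in Appendix \ref{cousin-section}.

\begin{lemma}\label{cousin}
\mbox{}
\begin{enumerate}
\item The small transformations of $W_I$ form a group, and $\|\Phi^{-1}\|=\|\Phi\|$.
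\item Let $\Phi_j$, $j>j_0$, be small transformations of $W_{\{j\}}$ with $\|\Phi_j\|\leq\epsilon<1$ and $\|\Phi_j\|\to0$. Then there are small transformations $\Psi_j$ of $W_{[j,j+1]}$, $j\geq j_0$, such that $\|\Psi_j\|\leq\epsilon$ and $\Psi_j=\Phi_j\Psi_{j-1}$ on $W_{\{j\}}$ for all $j>j_0$.
\end{enumerate}
\end{lemma}

\subsection{Parametrization over one annulus}

\begin{lemma}\label{local}
There are an integer $c>0$ and a parametrization $\xi_0=\bx_0/u$ on $\{0\leq\val z\leq1,\ \val s\geq c\}$ with $\bx_0(z,0)=\Theta(z)$ and with the following properties.
\begin{enumerate}
\item The map $p:=[\bx_0]$ to $\pp^2$ has invertible differential.
\item On $\{\val z=0,\ \val s\geq c\}$ we have $\xi_0\gamma_0=\xi_0\Phi_0$, where $\Phi_0$ is a small transformation which is the identity on $\{s=0\}$.
\item For every $K$, the map $p$ is injective on the $K$-points with $0\leq\val z<1$.
\end{enumerate}
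\end{lemma}

\begin{proof}
We work first on the larger annulus $-1\leq\val z\leq2$. Since $E$ is smooth, the functions $\partial_iF(\Theta(z))$ have no common zero. So there is an analytic vector $\Xi(z)$ with $dF_{\Theta(z)}(\Xi(z))=1$. Then $F(\Theta+\sigma\Xi)=\sigma+O(\sigma^2)$, and for small $|s|$ the equation $F(\Theta+\sigma\Xi)=s$ has an analytic solution $\sigma(z,s)$ that vanishes at $s=0$. Put $\bx_0:=\Theta+\sigma\Xi$.

On $\{s=0\}$ the map $p$ equals $\pi$, and $F(\bx_0)=s$. So $dp$ is invertible for small $|s|$, which gives (1). By (F1), $p$ is a local isomorphism at the points of the compact set $S:=\{\val z=0,\ s=0\}$. It is injective on $S$, hence it is an open immersion on a neighbourhood of $S$.

Write $\xi_0\gamma_0=\bx_{-1}/u$, so that $\bx_{-1}(z,s)=z^3\bx_0(qz,z^{-9}s)$ and $\bx_{-1}(z,0)=\Theta(z)$. Near $S$ there is therefore a map $\beta$, equal to the identity on $\{s=0\}$, with $p\beta=[\bx_{-1}]=p\gamma_0$. Define $g$ and $h$ by $z\circ\beta=zg$ and $\bx_0\circ\beta=h\bx_{-1}$. Applying $F$ to the last equation gives $s\circ\beta=sh^3$. On $\{s=0\}$ we have $g=h=1$, and we shrink the domain of $\beta$ so that $|g-1|,|h-1|<1$ on it. This gives (2) for large $c$.

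For (3), let $\mathcal R$ be the fibre product over $\pp^2$ of two copies of $\{-1<\val z<2,\ |s|<\delta\}$, with $\delta$ small. It is \'etale over each factor. Hence the diagonal, the graph $\{(\gamma_0P,\beta P)\}$ and the transpose of this graph are open subspaces of $\mathcal R$. Let $\mathcal R_c\subset\mathcal R$ be the compact set where both points satisfy $0\leq\val z\leq1$ and $\val s\geq c$. On $\bigcap_c\mathcal R_c$ both points have $s=0$, and the ratio of their $z$-coordinates is $1$, $q$ or $q^{-1}$. So this intersection is covered by the three open subspaces, and the same holds for $\mathcal R_c$ when $c$ is large. On the graph and its transpose the two values of $\val z$ differ by exactly one. This proves (3).
\end{proof}

\subsection{Parametrization by a punctured bidisc}
Put $\xi_j:=\xi_0\gamma_0^{-j}$. Its domain contains all points with $j\leq\val z\leq j+1$ and $\val s+3\kappa(\val z)\geq c$. Fix an integer $j_0\geq1$ with $3\kappa(j_0)>c$. Then $\xi_j$ is defined on $W_{[j,j+1]}$ for all $j\geq j_0$.

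\begin{prop}\label{global}
There are small transformations $\Psi_j$ of $W_{[j,j+1]}$, $j\geq j_0$, and a small transformation $(G,H)$ of the bidisc $W_{[j_0,\infty]}$ with the following properties.
\begin{enumerate}
\item The maps $\xi_j\Psi_j$ glue to a parametrization $\xi$ on $W_{[j_0,\infty]}\setminus\{z=0\}$.
\item Where $|s|\leq|z|^9$ we have $\xi\gamma=\xi$, for
\[
\gamma(z,s,u):=(qzG,\ z^{-9}sH^3,\ z^{-3}uH),
\]
the functions $G$ and $H$ being evaluated at $(z,s/z^9)$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $\Phi_0=(g,h)$ and put $\Phi_j:=\gamma_0^j\Phi_0\gamma_0^{-j}$. The map $\gamma_0^j$ multiplies $u$ by a constant times $z^{-3j}$, so
\[
\Phi_j=\bigl(g\circ\gamma_0^{-j},\ (g^{-3j}h)\circ\gamma_0^{-j}\bigr).
\]
This is a small transformation of $\{\val z=j,\ \val s\geq c-3\kappa(j)\}$. It is the identity on $\{s=0\}$, and $\xi_{j-1}=\xi_j\Phi_j$. By the Schwarz lemma in the variable $s$, its restriction to $W_{\{j\}}$ has norm at most $|q|^{3\kappa(j)-c}$ for $j\geq j_0$. So Lemma \ref{cousin} applies with $\epsilon=|q|^{3\kappa(j_0)-c}$ and provides the $\Psi_j$. On $W_{\{j\}}$ we get $\xi_j\Psi_j=\xi_j\Phi_j\Psi_{j-1}=\xi_{j-1}\Psi_{j-1}$, which is (1).

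On the part of $W_{[j,j+1]}$ where $|s|\leq|z|^9$ put $\gamma:=\Psi_{j+1}^{-1}\gamma_0\Psi_j$. These maps agree on the overlaps, because for $\val z=j$
\[
\Psi_{j+1}^{-1}\gamma_0\Psi_j=\Psi_j^{-1}\Phi_{j+1}^{-1}\gamma_0\Phi_j\Psi_{j-1}=\Psi_j^{-1}\gamma_0\Psi_{j-1}.
\]
By construction $\xi\gamma=\xi$, and $\gamma$ has the form stated in (2), where $G,H$ are analytic on $W_{[j_0,\infty]}\setminus\{z=0\}$ and $|G-1|,|H-1|\leq\epsilon$. Being bounded, $G$ and $H$ have no negative powers of $z$ in their Laurent expansions. So they extend across $\{z=0\}$ with the same bound.
\end{proof}

\section{Construction of the compactifications}\label{construction}

Let $n\geq3$. Give $\pp^n$ the coordinates $[x_1:\cdots:x_n:w]$, with $\A^n=\{w\neq0\}$. Write $x=(x_1,x_2,x_3)$ and $y=(x_4,\ldots,x_n,w)$. We regard $E$ as the curve $\{F(x)=0,\ y=0\}$ in the hyperplane at infinity, and put
\[
\varphi:=(F,x_4,\ldots,x_n):\A^n\to\A^{n-2}.
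\]

\subsection{Three blow-ups}\label{blowups}
Let $\Gm$ act on the space $\A^{n-1}$ with coordinates $(s,y)$ with weights $(3,1,\ldots,1)$. Blow up the origin. Then blow up, twice in succession, the intersection of the newest exceptional divisor with the strict transform of $\{s=0\}$. The result is a smooth toric variety $\hat Y$. Its last exceptional divisor $B$ is smooth and projective, and it corresponds to the ray through $(3,1,\ldots,1)$. Hence the union $Y$ of the affine toric charts which meet $B$ is the total space of a line bundle over $B$, on which $\Gm$ acts by scalars. One of these charts has fibre coordinate $w$ and base coordinates
\begin{equation}\label{chart}
(s/w^3,\ x_4/w,\ \ldots,\ x_n/w).
\end{equation}
The function $s$ is homogeneous of degree three on $Y$. We choose a continuous norm on this line bundle, scaled so that $|s(v)|\leq|v|^3$ for all $v\in Y$.

Perform the same blow-ups on $\pp^n$, with $F(x)$ in place of $s$. We obtain a smooth projective variety $\tilde X$ and a morphism $\tilde X\to\pp^n$ which is an isomorphism outside $E$. Over $\{x\neq0\}$,
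\[
\tilde X=\{(x,v)\in(\A^3\setminus\{0\})\times\hat Y:\ F(x)=s(v)\}/\Gm,
\]
and we write its points as $[x:v]$. The condition $v\in B$ defines a divisor $Z\cong E\times B$. It is this divisor that will be replaced.

A parametrization $\bx/u$ induces the map $(z,v)\mapsto[\bx(z,s(v)):v]$ from a part of $\Gm\times Y$ to $\tilde X$. A map of the form $(z,s,u)\mapsto(z',\lambda^3s,\lambda u)$, with $z',\lambda$ functions of $(z,s)$, induces the map $(z,v)\mapsto(z',\lambda v)$, which we denote by the same letter. These rules are compatible with composition. Let $\psi_0$ and $\psi$ be the maps induced by $\xi_0$ and $\xi$. On $\Gm\times Y$ put
\[
a:=\val z,\qquad b:=\val v,\qquad N:=b+\kappa(a).
\]
The maps $\gamma_0$ and $\gamma$ act on $(a,b)$ by $(a,b)\mapsto(a+1,b-3a)$, and small transformations act trivially. So all of them preserve $N$.

The map $\psi$ is defined on the open set $\cW:=\{a>j_0,\ b>0\}\subset\Gm\times Y$, and
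\begin{equation}\label{psi}
\psi=\psi_0\gamma_0^{-j}\Psi_j\quad\text{where }j\leq a\leq j+1,
\qquad\qquad \psi\gamma=\psi\quad\text{where }b>3a.
\end{equation}
The map $\psi_0$ is obtained from $p$ by base change along $[x:v]\mapsto[x]$. So Lemma \ref{local}(1) shows that $\psi$ is \'etale.

\subsection{The new divisor}
Let $Y^\vee$ be the dual line bundle. The variety
\[
\{(z,v,v')\in\A^1\times(Y\times_BY^\vee):\ \langle v,v'\rangle=z^3\}
\]
is a family of $A_2$ singularities over $B$. Let $T$ be its fibrewise minimal resolution. In terms of a fibre coordinate $v$, the charts of $T$ are $(v/z^i,z^{i+1}/v)$ for $i=0,1,2$. Thus $T$ is smooth, and $T\setminus\{z=0\}=\Gm\times(Y\setminus B)$.

Consider the open subset $\{|v|<1,\ |v'|<|q|^{-1}\}$ of $T$. Where $z\neq0$ it is given by $0<b<3a+1$, so that
\[
a>-1/3\qquad\text{and}\qquad\kappa(a)<N<\kappa(a+1)+1.
\]
Hence $N$ extends to it continuously, with the value $\infty$ exactly on $\{z=0\}$. Fix a real number $C>\max\{c,\kappa(j_0+2)+1\}$ and put
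\[
\cP:=\{|v|<1,\ |v'|<|q|^{-1},\ N>C\}.
\]
On $\cP$ we have $a>j_0+1$. So the two open subsets
\[
O:=\cP\cap\{|v|>|q|\},\qquad O':=\cP\cap\{|v'|>1\}
\]
are disjoint. On $O$ we use the coordinates $(z,v)$. On $O'$ we use $(z,\tilde v)$, where $\tilde v=v/z^3$ is the point of $Y$ dual to $v'$; it satisfies $|q|<|\tilde v|<1$. In these coordinates
\[
\gamma(z,\tilde v)=\bigl(qz\,G(z,s(\tilde v)),\ H(z,s(\tilde v))\,\tilde v\bigr).
\]
By Proposition \ref{global} this formula makes sense at $z=0$ too. It is the composition of a small transformation, which is invertible by Lemma \ref{cousin}(1), with multiplication of $z$ by $q$. As it preserves $N$, it is an isomorphism $O'\to O$.

Let $\cN$ be the smooth space obtained from $\cP$ by identifying $O'$ with $O$ via $\gamma$. The function $N$, the projection to $B$ and the divisor $\{z=0\}$ descend to $\cN$. We call this divisor $Z'$. Its fibres over $B$ are cycles of rational curves.

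\begin{lemma}\label{N}
The space $\cN$ is Hausdorff, and $\{N\geq C'\}\subset\cN$ is compact for every $C'>C$.
\end{lemma}

\begin{proof}
A pair $(P,P')$ in the closure of the graph of $\gamma$ in $\cP\times\cP$ satisfies $|v'(P)|\,|v(P')|=1$. Since $|v(P')|<1$, we get $P\in O'$. So the graph is closed and $\cN$ is Hausdorff. The set $\{N\geq C'\}$ is the image of the compact subset of $\cP$ defined by $|v|\leq|q|^{1/2}$, $|v'|\leq|q|^{-1/2}$ and $N\geq C'$.
\end{proof}

\subsection{Gluing}

\begin{lemma}\label{embedding}
The map $\psi$ induces an open immersion $\cN\setminus Z'\to\tilde X\setminus Z$. For $C'>C$ the set
\[
V_{C'}:=Z\cup\psi\bigl(\{P\in\cN:\ C'\leq N(P)<\infty\}\bigr)
\]
is a compact neighbourhood of $Z$ in $\tilde X$, and $\bigcap_{C'}V_{C'}=Z$.
\end{lemma}

\begin{proof}
By \eqref{psi}, $\psi$ induces an \'etale map $\cN\setminus Z'\to\tilde X\setminus Z$. A $K$-point of $\cN\setminus Z'$ has a unique representative $P\in\cP$ with $0<b\leq3a$, that is, with
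\begin{equation}\label{fund}
\kappa(a)<N\leq\kappa(a+1).
\end{equation}
Put $j=\lfloor a(P)\rfloor$ and $Q:=\gamma_0^{-j}\Psi_j(P)$. Then $\psi(P)=\psi_0(Q)$. For a given value $N>C$, each class of real numbers modulo $\zz$ contains exactly one solution $a$ of \eqref{fund}, and this solution exceeds $j_0+1$. Therefore $P\mapsto Q$ is a bijection from the $K$-points of $\cN\setminus Z'$ to the $K$-points of $\Gm\times Y$ with $0\leq a<1$ and $C<N<\infty$.

At such points $\val s\geq3b\geq3N>c$. If two of them have the same image under $\psi_0$, they have the same $(z,s)$ by Lemma \ref{local}(3). They then have the same vector $\bx_0(z,s)$, and hence the same $v$. The first assertion now follows from (F1).

The same bijection shows that $V_{C'}=\psi_0(\{0\leq a\leq1,\ N\geq C'\})$. Here the points with $v\in B$ give $Z$, and those with $a=1$ add nothing new by Lemma \ref{local}(2). So the sets $V_{C'}$ are compact and their intersection is $Z$. By \eqref{psi}, $V_{C'}$ contains $\psi(\cW\cap\{N>C'\})$. This set contains $Z$, and it is open because $\psi$ is \'etale.
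\end{proof}

\begin{prop}\label{compactification}
The space $X$ obtained by gluing $\tilde X\setminus Z$ and $\cN$ along $\psi$ is a compactification of $\A^n$. The components of $\varphi$ are meromorphic on $X$.
\end{prop}

\begin{proof}
Both pieces are smooth and Hausdorff. A point of $\tilde X\setminus Z$ lies outside some $V_{C'}$, and then the disjoint open sets $\tilde X\setminus V_{C'}$ and $\{N>C'\}\subset\cN$ separate it from $Z'$. So $X$ is Hausdorff. It is the union of two compact sets, namely $\{N\geq C'\}\subset\cN$ and the complement in $\tilde X$ of the interior of $V_{C'}$. By (F2) it is proper. It is connected since $\A^n$ is dense.

The function $w$ is linear on the fibres of $Y$, so it is a section of $Y^\vee$. The complement of $\A^n$ in $\cN$ is the union of $Z'$ and the preimage of the zero divisor of this section. Its complement in $\tilde X\setminus Z$ is algebraic. So $X\setminus\A^n$ is a closed analytic subset. Finally, the components of $\varphi$ are rational on $\tilde X$, and on $\cN$ they are the pullbacks of the rational functions \eqref{chart} on $B$.
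\end{proof}

Since $C$ can be taken arbitrarily large, the construction takes place in an arbitrarily small neighbourhood of $E$. We may therefore perform it simultaneously along pairwise disjoint translates $E_1,\ldots,E_l$ of $E$ under $\mathrm{GL}_n(k)$. We denote the resulting compactification by $X(E_1,\ldots,E_l)$. It contains $\pp^n\setminus\bigcup_iE_i$ as an open subset. Let $\varphi_i$ be the translate of $\varphi$ which belongs to $E_i$, and let $k[\varphi_i]\subset k[x_1,\ldots,x_n]$ be the ring generated by its components.

\section{Hypersurfaces and meromorphic functions}\label{functions}

The map $\varphi$ is flat, and its fibres $\{F=\mathrm{const}\}$ are geometrically integral, since their curve at infinity $E$ is. So the preimage of an integral hypersurface in $\A^{n-2}$ is integral. This has two consequences. First, an irreducible polynomial whose zero set does not dominate $\A^{n-2}$ lies in $k[\varphi]$. Second, every factor of a non-zero element of $k[\varphi]$ lies in $k[\varphi]$. In particular $k[\varphi]$ is algebraically closed in $k[x_1,\ldots,x_n]$.

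\begin{thm}\label{field}
Let $X=X(E_1,\ldots,E_l)$ and $R:=\bigcap_ik[\varphi_i]$.
\begin{enumerate}
\item If $M$ is a closed analytic hypersurface in $X$, then each irreducible component of $M\cap\A^n$ is the zero set of an irreducible polynomial that belongs to $R$.
\item The field of meromorphic functions on $X$ is the field of fractions of $R$.
\end{enumerate}
\end{thm}

\begin{proof}
Since $\dim M=n-1>1$, we can apply (F3) to the part of $M$ in $\pp^n\setminus\bigcup_iE_i$. It shows that $M\cap\A^n$ is algebraic. Let $f$ be an irreducible polynomial which defines one of its components, and suppose that $f\notin R$. We may assume that $E_1=E$ and $f\notin k[\varphi]$. Then $\{f=0\}$ dominates $\A^{n-2}$. As $k$ is infinite, there is $t\in\A^{n-2}(k)$ such that $\Gamma:=M\cap\varphi^{-1}(t)$ is a non-empty curve. Regard $t$ as a point of $B$ by \eqref{chart}, and let $\cN_t$ and $\cW_t$ be the fibres over it. These are surfaces.

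The set $M\cap\cN_t$ is a closed analytic curve. The union $\Gamma'$ of its components which are not contained in $Z'$ is closed, and meets $Z'$ in finitely many points. Choose $b_0\in(0,1)$ so that the compact set $\{z=0,\ b=b_0\}$ in the chart $O$ of $\cN_t$ contains none of these points. Then $\Gamma'$ misses a neighbourhood of that set. So there is a number $a_1$ such that
\begin{equation}\label{miss}
\psi(P)\notin\Gamma\qquad\text{for all }P\in\cW_t\text{ with }b(P)=b_0\text{ and }a(P)\geq a_1.
\end{equation}

On the other hand, the closure of $\varphi^{-1}(t)$ in $\tilde X$ is obtained by adding $E\times\{t\}$. So the closure $\bar\Gamma$ of the affine curve $\Gamma$ meets $E\times\{t\}$. Hence the curve $\psi^{-1}(\bar\Gamma)\subset\cW_t$ passes through a rigid point with $v=0$, and $v$ does not vanish identically on any of its branches. Near this point $a$ has a constant value $a_0$, while $b$ takes every sufficiently large real value on the curve. For each large integer $j$ we can thus find $P\in\psi^{-1}(\Gamma)$ with
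\[
a(P)=a_0,\qquad b(P)=b_0+\kappa(a_0+j)-\kappa(a_0).
\]
For $0\leq i\leq j$ the iterate $\gamma^iP$ has $a=a_0+i$ and $b=b_0+\kappa(a_0+j)-\kappa(a_0+i)>0$, so all these iterates are defined. By \eqref{psi} we have $\psi(\gamma^jP)=\psi(P)\in\Gamma$. But $\gamma^jP$ has $b=b_0$ and $a=a_0+j$, which contradicts \eqref{miss}. This proves (1).

The elements of $R$ are meromorphic on $X$ by Proposition \ref{compactification}. Conversely, let $g\neq0$ be meromorphic on $X$. By (1) its divisor on $\A^n$ is the divisor of a quotient of elements of $R$. By (F4), $g$ is a constant multiple of that quotient.
\end{proof}

\begin{thm}\label{main}
Let $k$ be any field which is complete for a non-trivial non-archimedean absolute value.
\begin{enumerate}
\item For $n\geq3$, the space $\A^n$ has a smooth proper compactification of algebraic dimension $n-2$.
\item For $n\geq4$ and $0\leq d\leq n-4$, it has one of algebraic dimension $d$. For $d=0$ this compactification can be chosen so that its only meromorphic functions are the constants and none of its hypersurfaces meets $\A^n$.
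\end{enumerate}
\end{thm}

\begin{proof}
For (1) take $X(E)$. By Theorem \ref{field} its field of meromorphic functions is $k(F,x_4,\ldots,x_n)$.

For (2) first let $d=0$. Suppose that pairwise disjoint $E_1,\ldots,E_l$ have been chosen and that $R=\bigcap_ik[\varphi_i]$ contains a non-constant polynomial $f$. The hyperplane at infinity has dimension at least three. So a general translate $E_{l+1}$ of $E$ misses $E_1,\ldots,E_l$, and the leading form of $f$ does not vanish identically on it. The components of $\varphi_{l+1}$ are homogeneous forms which vanish on $E_{l+1}$. Hence so is the leading form of any non-constant element of $k[\varphi_{l+1}]$, and therefore $f\notin k[\varphi_{l+1}]$. The ring $R\cap k[\varphi_{l+1}]$ is algebraically closed in $k[x_1,\ldots,x_n]$ and does not contain $f$, so its transcendence degree is less than that of $R$. After finitely many steps we reach $R=k$, and Theorem \ref{field} gives the assertion.

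For general $d$, make this choice of cubics in the first $n-d\geq4$ variables, using translates under $\mathrm{GL}_{n-d}(k)$. Then $R=k[x_{n-d+1},\ldots,x_n]$.
\end{proof}

\appendix

\section{Factorization of small transformations}\label{cousin-section}

Here we prove Lemma \ref{cousin}. For $\Phi=(g,h)$ put $\Phi^\flat:=(g-1,h-1)$, so that $\|\Phi\|$ is the supremum norm of $\Phi^\flat$.

The supremum norm of an analytic function $f$ on $W_I$ is the largest of the norms of the terms of its Laurent expansion. A small transformation $\Psi=(g,h)$ multiplies the monomial $z^is^l$ by $g^ih^{3l}$, and $|g^ih^{3l}-1|\leq\|\Psi\|$. Hence
\[
\|f\circ\Psi-f\|\leq\|f\|\,\|\Psi\|.
\]
So composition with $\Psi$ is an isometric automorphism of the Banach algebra of $W_I$. It follows that $\Psi$ has the inverse $(1/g,1/h)\circ\Psi^{-1}$, where the functions are composed with the inverse map of $W_I$. This inverse is small and has the same norm. The same inequality gives
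\begin{equation}\label{additive}
\|(\Phi\Psi)^\flat-\Phi^\flat-\Psi^\flat\|\leq\|\Phi\|\,\|\Psi\|.
\end{equation}
In particular $\Phi\Psi$ is small, which proves (1). Applying \eqref{additive} to the product of $\Psi$ and $\Psi^{-1}\Phi$ we also get
\begin{equation}\label{distance}
\|\Psi^{-1}\Phi\|=\|\Phi^\flat-\Psi^\flat\|.
\end{equation}

For (2), write $\Phi_j^\flat=P_j+Q_j$, where $P_j$ collects the terms with non-negative powers of $z$ and $Q_j$ those with negative powers. Then $P_j$ converges for $\val z\geq j$ and $Q_j$ converges for $\val z\leq j$, and there both are bounded by $\|\Phi_j\|$. Define a small transformation $\Psi_i^{(1)}$ of $W_{[i,i+1]}$ by
\[
(\Psi_i^{(1)})^\flat:=\sum_{j_0<j\leq i}P_j-\sum_{j>i}Q_j.
\]
The series converges since $\|\Phi_j\|\to0$, and $\|\Psi_i^{(1)}\|\leq\epsilon$. On $W_{\{j\}}$ we have $(\Psi_j^{(1)})^\flat=\Phi_j^\flat+(\Psi_{j-1}^{(1)})^\flat$. By \eqref{additive} and \eqref{distance}, the transformations
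\[
\Phi_j^{(1)}:=(\Psi_j^{(1)})^{-1}\,\Phi_j\,\Psi_{j-1}^{(1)}
\]
satisfy $\|\Phi_j^{(1)}\|\leq\epsilon\|\Phi_j\|$. So they fulfil the hypotheses of (2) with $\epsilon^2$ in place of $\epsilon$.

Repeating this step, we obtain for each $m\geq1$ transformations $\Psi_j^{(m)}$ and $\Phi_j^{(m)}$ of norms at most $\epsilon^m$ such that
\[
\Phi_j\,\Psi_{j-1}^{(1)}\cdots\Psi_{j-1}^{(m)}=\Psi_j^{(1)}\cdots\Psi_j^{(m)}\,\Phi_j^{(m)}\qquad\text{on }W_{\{j\}}.
\]
By \eqref{distance} the products $\Psi_j^{(1)}\cdots\Psi_j^{(m)}$ converge as $m\to\infty$ to a small transformation $\Psi_j$ of norm at most $\epsilon$. In the limit $\Phi_j\Psi_{j-1}=\Psi_j$. \qed

\end{document}
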